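\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\gr}{gr}
\DeclareMath\Operator{\Wh}{Wh}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\re}{Re}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ka}{\mathfrak{a}}
\newcommand{\kb}{\mathfrak{b}}
\newcommand{\kc}{\mathfrak{c}}
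\newcommand{\kg}{\mathfrak{g}}
\newcommand{\kh}{\mathfrak{h}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\kl}{\mathfrak{l}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kq}{\mathfrak{q}}
\newcommand{\kr}{\mathfrak{r}}
\newcommand{\ks}{\mathfrak{s}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\ku}{\mathfrak{u}}
\newcommand{\kv}{\mathfrak{v}}
\newcommand{\kz}{\mathfrak{z}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\calR}{\mathcal{R}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\sh}{\mathsf{h}}
\newcommand{\sff}{\mathsf{f}}
\newcommand{\sC}{\mathsf{C}}
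\newcommand{\sH}{\mathsf{H}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\Bigwedge}{{\textstyle\bigwedge}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newenvironment{proofof}[1]
{\medskip\noindent \emph{Proof of #1.}}{\hfill $\square$\medskip}

\begin{document}

\title{Harish-Chandra's discrete series criterion for arbitrary algebraic subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $G$ be a real reductive group, $H$ any algebraic subgroup, and $\psi$ an algebraic homomorphism from $H$ to $\R$. We prove that $\Ind_H^G e^{i\psi}$ has an irreducible subrepresentation if and only if the affine space $d\psi+\kh^{\perp}$ has a nonempty open subset of elements with imaginary eigenvalues. All such subrepresentations are obtained from characters by cohomological and parabolic induction. The subgroup $H$ need not be reductive, spherical or unimodular. For unimodular $H$ and $\psi=0$, this answers a question of Harris and Oshima: $L^2(G/H)$ has a discrete series precisely if the elliptic elements of $\kh^{\perp}$ have nonempty interior.
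\end{abstract}

\tableofcontents

\section{Introduction}

The discrete series of a reductive group is governed by its elliptic elements. Harish-Chandra \cite{HC66} proved that a semisimple group $G$ has discrete series representations exactly when it has a compact Cartan subgroup, and he described them by their characters on that subgroup. Index theory gives other routes to these results, see \cite{AS, Lafforgue}. In particular, Hochs and Wang \cite{HW} deduced the character formula from a fixed point formula for proper actions. In this paper, we extend Harish-Chandra's existence criterion to all algebraic homogeneous spaces $G/H$. The action on such a space is not proper unless $H$ is compact, and our methods are not $K$-theoretic.

Let $\kh^{\perp}$ be the annihilator of the Lie algebra of $H$. Suppose first that $H$ is unimodular. The orbit method suggests that $L^2(G/H)$ has an irreducible subrepresentation if and only if
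\begin{equation}\label{eq crit}
\text{the elliptic elements of $\kh^{\perp}$ have nonempty interior in $\kh^{\perp}$.}
\end{equation}
For trivial $H$, this is Harish-Chandra's criterion. For symmetric spaces, it is the rank condition of Flensted-Jensen \cite{FJ} and Oshima--Matsuki \cite{OM}. Kr\"otz, Kuit, Opdam and Schlichtkrull conjectured it for real spherical spaces (Conjecture 1.1 in \cite{KKOS2}), and Kobayashi asked for a criterion for reductive $H$ (Problem 3.4 in \cite{Kobayashi}). Sufficiency of \eqref{eq crit} was proved for real spherical spaces in \cite{DKKS}, and for all unimodular algebraic $H$ by Harris and Oshima \cite{HO}. Question 1 in \cite{HO} asks whether it is necessary in that generality.

Our main result, Theorem \ref{thm main}, implies that it is. The theorem also covers subgroups that are not unimodular, and allows a twist by an additive character, as in Whittaker models. It includes an exhaustion statement: every discrete series representation is a summand of a representation obtained from a character by cohomological and parabolic induction.

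The proof has three parts. The first deals with the unipotent radical of $H$. This can be any unipotent subgroup, and taking invariants under it is not an exact functor. We use a sequence of Fourier expansions to reduce every pair $(H,\psi)$ to pairs of Whittaker type, for which exactness holds. The deformation that drives this reduction is adapted from the work of Gomez, Gourevitch and Sahi \cite{GGS} on degenerate Whittaker models.

The second part is algebraic. We show that if a module has a Whittaker vector, then so do its translates in the direction of its own parameter. This may be viewed as a vanishing theorem of `quantisation commutes with reduction' type; compare \cite{MN}. The proof uses Vogan's bottom layer argument \cite{Vogan79}, with types ordered by their distance to a zonotope as in \cite{SVdB}.

The third part shows that these translations preserve square integrability. Translating along a ray and then off the walls is the strategy used in \cite{KKOS2} for the group case. There it rests on asymptotic expansions of matrix coefficients, which are not available for general $G/H$. We replace them by difference equations for spectral measures, together with a decay estimate derived from Weyl's character formula. Once the parameter is generic and large, the asymptotic results of \cite{HO} apply.

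\section{Preliminaries and results}

Let $\bG$ be a connected reductive algebraic group over $\R$, and $G$ an open subgroup of $\bG(\R)$. We embed $\bG$ in some $\SL_m$, with image stable under transposition. We set $K=G\cap\SO(m)$, and identify $\kg^*$ with $\kg$ using the form $\ip{X}{Y}=\tr(XY)$. An element of $\kg$ is \emph{weakly elliptic} if its eigenvalues are imaginary, \emph{elliptic} if it is also semisimple, and \emph{hyperbolic} if it is diagonalisable over $\R$.

Let $\kt$ be a Cartan subalgebra of $\kg^{\C}$, with Weyl group $W$. The real span $\kt_{\R}$ of the integral weights is a Euclidean space with a rational structure. Real parts and complex conjugates in $\kt$ are taken with respect to $\kt_{\R}$. For a subspace $U\subset\kt_{\R}$, we write $z_U$ for the orthogonal projection of $z\in\kt$ to $U^{\C}$. We identify the centre $Z(\kg)$ of the enveloping algebra with $\C[\kt]^W$. The irreducible representation of $\bG$ with extremal weight $\mu$ is denoted by $F_{\mu}$, and half the sum of the weights of a module $E$ by $\rho(E)$.

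A \emph{discrete series representation} of a unitary representation is an irreducible subrepresentation. Recall that a unitary representation with an infinitesimal character is a direct sum of irreducibles. So discrete series representations exist precisely if the spectral measure of $Z(\kg)$ has an atom.

\subsection{The main result}

\begin{definition}
A \emph{datum} for $G$ is a pair $(H,\psi)$. Here $H<G$ is an open subgroup of $\bH(\R)$, for a real algebraic subgroup $\bH<\bG$, and $\psi\colon H\to\R$ is the restriction of an algebraic homomorphism to the additive group. We set
\[
\Pi(H,\psi)=\Ind_H^Ge^{i\psi},\qquad A(H,\psi)=\{\eta\in\kg^*;\ \eta|_{\kh}=d\psi\},
\]
where induction is unitary. The datum is \emph{elliptic} if $A(H,\psi)$ has a nonempty open subset consisting of weakly elliptic elements.
\end{definition}

Suppose for a moment that $G$ is connected. Let $\kq=\kl+\ku$ be a parabolic subalgebra of $\kg^{\C}$ defined by an element of $i\kk$. Let $\xi\in i\kk$ be central in $\kl$, such that $\xi-\rho(\ku)$ integrates to a character of $N_G(\kq)$. We write
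\[
\pi(\kq,\xi)=A_{\kq}(\xi-\rho(\ku))
\]
for the cohomologically induced module. Its infinitesimal character is $\xi+\rho_{\kl}$. The parameter $\xi$ is \emph{weakly fair} if $\ip{\xi}{\alpha}\geq0$ for all roots $\alpha$ in $\ku$. Then $\pi(\kq,\xi)$ is unitary, and cohomological induction of this character vanishes in all other degrees \cite{Vogan84, KV}.

\begin{theorem}\label{thm main}
Let $(H,\psi)$ be any datum.
\begin{enumerate}
\item[(a)] The representation $\Pi(H,\psi)$ has a discrete series representation if and only if $(H,\psi)$ is elliptic.
\item[(b)] Every discrete series representation of $\Pi(H,\psi)$ is a direct summand of
\[
\Ind_{M^0N}^G\bigl(\pi(\kq,\xi)\otimes1\bigr),
\]
for a parabolic subgroup with Levi decomposition $MN$, and a weakly fair parameter $(\kq,\xi)$ for the identity component $M^0$.
\end{enumerate}
\end{theorem}

Only countably many representations occur in (b), and their infinitesimal characters are rational.

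\subsection{Special cases and related results}

\begin{corollary}\label{cor HO}
Let $H<G$ be a closed unimodular subgroup with finitely many components, whose Lie algebra is algebraic. Then $L^2(G/H)$ has a discrete series representation if and only if \eqref{eq crit} holds. In that case it has infinitely many inequivalent ones, unless $\kh=\kg$.
\end{corollary}
\begin{proof}
For unimodular $H$, generic elements of $\kh^{\perp}$ are semisimple, by Theorem \ref{thm HO}(a) below. So \eqref{eq crit} means that $(H,0)$ is elliptic. The last claim is Theorem \ref{thm HO}(b).
\end{proof}

This answers Question 1 in \cite{HO}, and it contains the spherical and reductive cases mentioned in the introduction. For real spherical spaces, rationality of the infinitesimal characters was proved in \cite{KKOS1}. Maeda and Oshima \cite{MO} proved non-existence of discrete series for several families of reductive homogeneous spaces.

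Some restriction on the inducing character is needed. On the hyperbolic plane, the line bundle associated to the standard character $\chi$ of $\SO(2)<\SL(2,\R)$ has no discrete series, although $-i\,d\chi+\kk^{\perp}$ has an open set of elliptic elements. We also point out that Theorem \ref{thm main} does not determine which parameters occur in (b), nor their multiplicities.

\section{Unfolding}\label{sec unfold}

Call a datum \emph{good} if Theorem \ref{thm main} holds for it. This property is invariant under conjugation. In this section, we reduce the theorem to the following data.

\begin{definition}\label{def Whit}
Let $(\se,\sh,\sff)$ be an $\mathfrak{sl}_2$-triple in $\kg$, possibly zero, and let $\kg(j)$ be the eigenspaces of $\ad\sh$. Let $R$ be a reductive subgroup centralising the triple. Let
\[
\kv=\kv(1)\oplus\bigoplus_{j\geq2}\kg(j),
\]
where $\kv(1)\subset\kg(1)$ is $R$-stable and isotropic for the form $\ip{\sff}{[\cdot,\cdot]}$. Set $V=\exp\kv$ and $H=RV$. If $d\psi=\ip{\sff}{\cdot}$, then we call $(H,\psi)$ a \emph{Whittaker datum}.
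\end{definition}

\begin{proposition}\label{prop reduce}
Suppose that all Whittaker data with $H$ unimodular are good, for all groups $G$. Then all data are good.
\end{proposition}

\subsection{Two operations on data}

Let $(H,\psi)$ be a datum. Let $C<G$ be a connected unipotent subgroup normalised by $H$, with $[C,C]\subset\ker\psi$. Let $\Xi$ be the affine space of homomorphisms $\xi\colon C\to\R$ that equal $\psi$ on $C\cap H$. For $\xi\in\Xi$, let $H_{\xi}$ be its stabiliser in $H$. Define $\psi_{\xi}$ on $H_{\xi}C$ by $\psi_{\xi}(hc)=\psi(h)+\xi(c)$.

\begin{lemma}\label{lem Fourier}
If all data $(H_{\xi}C,\psi_{\xi})$ are good, then so is $(H,\psi)$.
\end{lemma}
\begin{proof}
The Fourier transform realises $\Ind_H^{HC}e^{i\psi}$ on $L^2(\Xi)$, where $C$ acts by $e^{i\xi}$ at the point $\xi$. The orbits of $H$ in $\Xi$ are locally closed. Disintegrating over them and inducing to $G$, we obtain
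\begin{equation}\label{eq unfold}
\Pi(H,\psi)\cong\int^{\oplus}_{\Xi/H}\Pi(H_{\xi}C,\psi_{\xi})\,d\xi,
\end{equation}
for the image of the Lebesgue measure class. An irreducible representation embeds in this integral if and only if it embeds in the integrand for a set of $\xi$ of positive measure. This gives (b). Since only countably many representations occur in (b), it also shows that $\Pi(H,\psi)$ has a discrete series representation if and only if $(H_{\xi}C,\psi_{\xi})$ is elliptic for a set of $\xi$ of positive measure.

Let $A_{\xi}$ be the fibre over $\xi$ of the surjective affine restriction map $A(H,\psi)\to\Xi$. Suppose that $\eta\in\kg^*$ restricts to $d\xi$ on $\kc$. Then the action by $\exp(x)$, for $x\in\kc$, changes $\eta|_{\kh}$ by $-d\xi([x,\cdot])$. These functionals fill the annihilator of $\kh_{\xi}$ in $\kh^*$. Hence $A(H_{\xi}C,\psi_{\xi})=C\cdot A_{\xi}$. The weakly elliptic set is invariant and semialgebraic, and a semialgebraic subset of an affine space has an interior point precisely if it has positive measure. So (a) follows from Fubini's theorem.
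\end{proof}

\begin{lemma}\label{lem parabolic}
Let $MN$ be a parabolic subgroup with $N\subset\ker\psi$ and $H\subset MN$. If the datum $(H\cap M,\psi)$ for $M$ is good, then so is $(H,\psi)$.
\end{lemma}
\begin{proof}
We have $\Pi(H,\psi)=\Ind_{MN}^G\Pi(H\cap M,\psi)$. The part of this representation with a given infinitesimal character is induced from the parts of $\Pi(H\cap M,\psi)$ with the finitely many infinitesimal characters lying over it. Furthermore, $A(H,\psi)=A(H\cap M,\psi)+\kn$, and adding an element of $\kn$ to an element of $\km$ does not change its eigenvalues.
\end{proof}

\subsection{Proof of Proposition \ref{prop reduce}}

For hyperbolic $\zeta\in\kg$, we write $\kg_{\zeta\geq j}$, $\kg_{\zeta=j}$, and so on, for sums of eigenspaces of $\ad\zeta$. Let $G_{\zeta}$ be the centraliser of $\zeta$, and $P_{\zeta}=G_{\zeta}\exp(\kg_{\zeta>0})$. For $\sff\in\kg_{\zeta=-2}$, we say that $(H,\psi)$ is \emph{adapted to} $(\zeta,\sff)$ if
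\[
\exp(\kg_{\zeta\geq2})\subset H\subset P_{\zeta},\qquad d\psi=\ip{\sff}{\cdot}\ \text{ on }\kg_{\zeta\geq2}.
\]
Every datum is adapted to $(0,0)$. We prove that a datum adapted to $(\zeta,\sff)$ is good, by induction on $\dim G$, and for fixed $G$ by descending induction on $\dim(G\cdot\sff)$.

Extend $\sff$ to an $\mathfrak{sl}_2$-triple with $\sh\in\kg_{\zeta=0}$ and $\se\in\kg_{\zeta=2}$. Then $\zeta-\sh$ is hyperbolic and centralises the triple. The image $\bar H$ of $H$ in $G_{\zeta}$ fixes $\sff$.

\medskip
\noindent\emph{Step 1: a deformation.} Suppose that $\zeta=\zeta_s:=\sh+sz$, where $s\geq0$, and $z$ is hyperbolic, is not central in $\kg$, and centralises the triple. Suppose also that
\begin{equation}\label{eq Hbar}
\bar H\subset P_z.
\end{equation}
If $s>0$, then \eqref{eq Hbar} is automatic. Indeed, the centraliser of $\sff$ lies in $P_{-\sh}$, and $-\sh=sz-\zeta_s$. We claim that $(H,\psi)$ is good.

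Call a real number $t$ \emph{critical} if $\ad\zeta_t$ has eigenvalue $0$ or $2$ on $\kg_{z\neq0}$. We use a further induction on the number of critical values larger than $s$. By \eqref{eq Hbar}, we have $H\subset P_{\zeta_{s'}}$ for $s'$ slightly larger than $s$. If there are no critical values larger than $s$, then $P_{\zeta_{s'}}\subset P_z$ and $\kg_{z>0}\subset\kg_{\zeta_s\geq2}$. Since $\sff$ is orthogonal to $\kg_{z>0}$, Lemma \ref{lem parabolic} applies to the proper parabolic subgroup $P_z$.

Otherwise, let $t$ be the next critical value. Then $H\subset P_{\zeta_t}$. The space $\kg_{\zeta_t>2}$ is contained in $\kg_{\zeta_s\geq2}$ and is orthogonal to $\sff$, so it lies in $\ker d\psi$. We may therefore apply Lemma \ref{lem Fourier} with $C=\exp(\kg_{\zeta_t\geq2})$. Each resulting datum is adapted to $(\zeta_t,\sff')$, for some $\sff'\in\kg_{\zeta_t=-2}$. Since $\kg_{\zeta_t=2}\cap\kg_{z\leq0}\subset\kg_{\zeta_s\geq2}$, we have $\sff'-\sff\in\kg_{z<0}$. Hence $\sff$ lies in the closure of $G_{\zeta_t}\cdot\sff'$.

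If $\dim(G\cdot\sff')>\dim(G\cdot\sff)$, then the new datum is good by induction. If not, then semicontinuity shows that $\ad\sff$ and $\ad\sff'$ have the same rank on every eigenspace of $\ad\zeta_t$. Their $G_{\zeta_t}$-orbits then have the same dimension, so they coincide. After conjugation, the new datum is adapted to $(\zeta_t,\sff)$, and fewer critical values remain. This proves the claim.

\medskip
\noindent\emph{Step 2: the remaining case.} If $\zeta-\sh$ is not central, then Step 1 applies with $s=1$. So we may assume that $\zeta=\sh$. Then $\bar H$ lies in the centraliser of the triple, which is reductive. By Step 1 with $s=0$, we may also assume that no noncentral hyperbolic element $z$ of that centraliser satisfies \eqref{eq Hbar}.

By the Borel--Tits theorem, $\bar H$ is then reductive. After conjugation by an element of $\exp(\kg_{\sh>0})$, we have $H=RV$, with $R=\bar H$ and $V$ as in Definition \ref{def Whit}. The restriction of $d\psi$ to $\kv(1)$ is $R$-invariant, and the form $\ip{\sff}{[\cdot,\cdot]}$ on $\kg(1)$ is nondegenerate. So conjugation by the exponential of an $R$-fixed element of $\kg(1)$ makes this restriction zero. We now have a Whittaker datum.

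Finally, let $z\in\kr$ be dual to the character $x\mapsto\tr(\ad x|_{\kv})$ of $\kr$. It is hyperbolic and fixed by $R$, so it is central in $\kg$. Then $\ip{z}{z}=\tr(\ad z|_{\kv})=0$. So $z=0$, and $H$ is unimodular. \hfill$\square$

\section{Translation}\label{sec transl}

In this section, all Lie algebras and groups are complex, and all groups are connected. We fix a Whittaker datum, with $\kh=\kr\oplus\kv$, and write $\psi$ for $d\psi$. We choose $\kt$ to contain a Cartan subalgebra $\ks$ of $\kr$, and fix positive roots for $\kr$.

A \emph{module} is a $\kg$-module $N$ on which the operators $x-\psi(x)$, for $x\in\kh$, integrate to an algebraic action by $\bH$, possibly after a twist by a rational character of $\kr$. We write $N^{\psi}$ for the space of vectors killed by all these operators, and we set
\[
\Wh(N)=N^{\bV}\otimes\C_{\rho(\kv)}.
\]
The \emph{types} of $N$ are the highest weights of the $\kr$-module $\Wh(N)$. For a rational character $\chi$ of $\kr$, the module
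\[
Q_{\chi}=U(\kg)\otimes_{U(\kh)}\C_{\psi+\chi-\rho(\kv)}
\]
is generated by a vector of type $\chi$. If $\kh$ is unimodular, then $\rho(\kv)=0$. In that case we write $Q$ for the module with $\chi=0$, so that $N^{\psi}=\Hom_{\kg}(Q,N)$.

Let $\Theta\subset\kt_{\R}$ be a finite set of rational vectors. An integral weight $\mu$ is \emph{admissible} for $\lambda\in\kt$ if there is an $a\geq0$ such that
\[
\ip{\mu}{\vartheta}=a\ip{\lambda}{\vartheta}\quad\text{for all $\vartheta\in\Theta$ with $\ip{\lambda}{\vartheta}\in\Z$.}
\]
Suppose we are given finitely many rational linear maps $\phi$ on $\kt_{\R}$, and rational lattices in their targets. For a suitable $\Theta$, admissibility implies that
\begin{equation}\label{eq adm}
\phi(\mu)=a\,\phi(\lambda)\quad\text{whenever $\phi(\lambda)$ lies in the given lattice.}
\end{equation}
This remains true if $\Theta$ is enlarged, or if its elements are replaced by positive integer multiples. We will use \eqref{eq adm} for finitely many maps and lattices, all depending on the datum only, and we choose $\Theta$ accordingly.

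\begin{theorem}\label{thm transl}
Suppose that $\kh$ is unimodular. There is a rational vector $\beta\in\kt_{\R}$ with the following properties.
\begin{enumerate}
\item[(a)] Every element of $Z(\kg)$ that vanishes on $\beta+\beta^{\perp}$ annihilates $Q$.
\item[(b)] Let $N$ be a nonzero quotient of $Q$ with an infinitesimal character. This character has a representative $\beta+\lambda$, with $\lambda\perp\beta$, for which the following holds. If $\mu\perp\beta$ is admissible for $\lambda$, then $\beta+\lambda+n\mu$ is an eigenvalue of $Z(\kg)$ on $(N\otimes F_{n\mu})^{\psi}$, for infinitely many $n\geq1$.
\end{enumerate}
\end{theorem}

We will often use Kostant's theorem: if $N$ has generalised infinitesimal character $\lambda$, then those of $N\otimes F$ are of the form $\lambda+\nu$, for weights $\nu$ of $F$. See \cite{KV} for this and for the standard facts on Lie algebra homology used below.

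\begin{lemma}\label{lem norm}
Let $\mu$ be admissible for $\lambda$. Let $w\in W$, and let $\nu$ be an integral weight with $|\nu|\leq n|\mu|$. If $w(\lambda+n\mu)=\lambda+\nu$, then $w\lambda=\lambda$, $w\mu=\mu$ and $\nu=n\mu$.
\end{lemma}
\begin{proof}
The vector $\delta=w\lambda-\lambda=\nu-nw\mu$ is integral. By \eqref{eq adm} for $\phi=w-1$, the vector $\mu-a\lambda$ is fixed by $w$, so it is orthogonal to $\delta$. Hence $\ip{w\mu}{\delta}=a\ip{w\lambda}{\delta}=a|\delta|^2/2\geq0$. It follows that $|\nu|^2\geq n^2|\mu|^2+|\delta|^2$, so $\delta=0$.
\end{proof}

\subsection{Kazhdan filtrations}

We follow Gan and Ginzburg \cite{GG}. Set $A=\sff+\kh^{\perp}$. Let $B$ be a complement to $[\kv,\sff]$ in $\kh^{\perp}$, stable under $\bR$ and $\ad\sh$. Then the action map
\begin{equation}\label{eq slice}
\bV\times(\sff+B)\to A
\end{equation}
is an isomorphism. Indeed, it is \'etale at $(1,\sff)$, and it is equivariant for the contracting action by $\C^{\times}$ that has weight $j+2$ on $\kg(j)$. Write $\kb=B^*$. As $\bR$-modules,
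\begin{equation}\label{eq decomp g}
\kg\cong\kr\oplus\kv\oplus\kv^*\oplus\kb.
\end{equation}
In particular, the weights of $\kb$ are symmetric about the origin.

A \emph{Kazhdan filtration} of a module is an increasing, exhaustive filtration, bounded below, with two properties: every $x\in\kg(j)$ has degree at most $2-j$, and $x-\psi(x)$ has degree at most $-j$ if $x\in\kh\cap\kg(j)$. Then $\gr N$ is an equivariant $\C[A]$-module, so $\gr N\cong\C[\bV]\otimes(\gr N)^{\bV}$ by \eqref{eq slice}. Hence $\gr N$ and $N$ have no higher $\kv$-cohomology, and $\gr(N^{\bV})=(\gr N)^{\bV}$.

The module $Q_{\chi}$ has a Kazhdan filtration with $\gr Q_{\chi}=\C[A]$, up to a character. So does $Q_{\chi}\otimes F$, if a vector in $F$ of $\sh$-weight $j$ is given degree $-j$. Symbols of its elements are $F$-valued functions on $A$.

An arbitrary module $N$ has a Kazhdan filtration as well. Let $N_k$ consist of the vectors killed by all products of operators $x-\psi(x)$, with $x\in\kv$, of total $\sh$-weight larger than $k$. The two properties follow by commuting $x$ to the left in such a product, using $\kg(j)\subset\ker\psi$ for $j>2$. For this filtration, $\gr(N^{\bV})=N^{\bV}$ lies in degree zero, so $\kb$ acts on it by zero. We conclude that $\Wh$ is an exact and faithful functor, and that $N\mapsto N^{\psi}$ is exact.

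\subsection{Homology}

Let $y\in\ks$ be rational and dominant. Subscripts $+$, $0$, $\geq0$ will refer to eigenvalues of $y$, which we call \emph{levels}. The triple lies in $\kg_0$, and $(\kh_0,\psi)$ is a Whittaker datum for $\kg_0$. We denote its functor $\Wh$ by $\Wh_0$, and its induced modules by $Q^0_{\chi}$. Consider the Chevalley--Eilenberg complex
\[
\sC(N)=\Bigwedge\kg_+\otimes N\otimes\C_{-\rho(\kg_+)},
\]
and its homology $\sH(N)$. These are modules for the datum $(\kh_0,\psi)$. By the Casselman--Osborne theorem, $Z(\kg)$ acts on $\sH(N)$ through the inclusion $Z(\kg)\subset Z(\kg_0)$ of invariant polynomials.

Let $\omega$ span the top exterior power of $\kh_+$. For $v\in N^{\bV}$ killed by $\kr_+$, the chain $\omega\otimes v$ is a cycle, whose class we denote by $[v]$. If $v$ has weight $\tau$ in $\Wh(N)$, then by \eqref{eq decomp g} the weight of $[v]$ in $\Wh_0(\sH(N))$ is
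\[
\tau_0:=\tau+\rho(\kr_+)-\rho(\kb_+).
\]

Suppose $N$ has a Kazhdan filtration. We filter $\sC(N)$ by giving $\kg_+\cap\kg(j)$ degree $2-j$, and its subspace $\kh_+\cap\kg(j)$ degree $-j$. This is a Kazhdan filtration for $\kg_0$, and the differential preserves it. The complex $\gr\sC(N)$ is the Chevalley--Eilenberg complex of $\kh_+$ with values in the Koszul complex $\Bigwedge(\kg_+/\kh_+)\otimes\gr N$. This Koszul complex computes the derived restriction of $\gr N$ to the affine subspace
\[
A_{\geq0}:=A\cap\kg_{\geq0}\cong\bV_{\geq0}\times(\sff+B_{\geq0}).
\]

\begin{lemma}\label{lem Q}
Let $c=\ip{\chi_0}{y}$, and let $F$ be a finite-dimensional representation of $\bG$.
\begin{enumerate}
\item[(a)] All levels in $\sH(Q_{\chi})$ are at most $c$. The part of level $c$ is the module $Q^0_{\chi_0}$ generated by $[1]$.
\item[(b)] Every class of level $l$ in $\sH(Q_{\chi}\otimes F)$ comes from $\sH(Q_{\chi}\otimes F_{\geq l-c})$.
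\item[(c)] Let $\kh$ be unimodular and $\chi=0$, and let $T\in(Q\otimes F)^{\psi}$. Then $[T]$ comes from a class in $\sH(Q\otimes F_{\geq0})$ with the following property. Its image $T^0\in Q^0_{\chi_0}\otimes F_0$ has degree at most $\deg T$, and its symbol in that degree is the $F_0$-component of the symbol of $T$, restricted to $A\cap\kg_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The complex $\gr\sC(Q_{\chi})$ is quasi-isomorphic to $\Bigwedge\kh_+\otimes\C[A_{\geq0}]$, twisted by a character. Its largest level is $c$, and this is attained on $\omega\otimes\C[A\cap\kg_0]$. That proves (a). It also shows that $\gr\sC(Q_{\chi}\otimes F/F_{\geq l-c})$ is acyclic at level $l$, which gives (b).

In (c), we can therefore write $\omega\otimes T=u+\partial u'$, where $u\in\sC(Q\otimes F_{\geq0})$, and $u$ and $u'$ have degrees at most $\deg T$. The image of the symbol of $u'$ in $\Bigwedge\kh_+\otimes\C[A_{\geq0}]\otimes F$ is zero, because its homological degree exceeds $\dim\kh_+$. So the symbols of $u$ and $\omega\otimes T$ have the same image there.
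\end{proof}

Consider the zonotope
\[
\Delta=\Bigl\{\tfrac12\sum_{\gamma}t_{\gamma}\gamma;\ 0\leq t_{\gamma}\leq1\Bigr\},
\]
where $\gamma$ runs over the weights of $\kb$, with multiplicities. It is invariant under $-1$ and under the Weyl group $W_{\kr}$. For a dominant rational weight $\tau$, let $p(\tau)$ be the point in $\Delta$ closest to $\tau+\rho_{\kr}$, and set
\[
\beta(\tau)=\tau+\rho_{\kr}-p(\tau).
\]
This vector is rational. The function $\ip{\cdot}{\beta(\tau)}$ attains its maximum on $\Delta$ at $p(\tau)$. Comparing $p(\tau)$ with its reflections, we see that $\beta(\tau)$ is dominant. If we take $y=\beta(\tau)$, then $p(\tau)\in\rho(\kb_+)+\Delta_0$, where $\Delta_0$ is the zonotope of $\kb_0$. Therefore
\begin{equation}\label{eq tau0}
\tau_0+\rho_{\kr_0}\in y+\Delta_0.
\end{equation}

\begin{lemma}\label{lem bottom}
Suppose that $\tau$ minimises $|\beta(\tau)|$ among the types of $N$, and take $y=\beta(\tau)$. Then $[v]\neq0$ for every highest weight vector $v\in\Wh(N)$ of weight $\tau$.
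\end{lemma}
\begin{proof}
Use the filtration for which $N^{\bV}$ has degree zero. The derived restriction of $\gr N$ to $A_{\geq0}$ has homology $\C[\bV_{\geq0}]\otimes\Bigwedge\kb_+\otimes N^{\bV}$. Taking $\kv_+$-homology and $\bV_0$-invariants replaces the first factor by the top exterior power of $\kv_+$. So $\Wh_0(\sH(N))$ is computed by spectral sequences of $\kr_0$-modules, starting from
\begin{equation}\label{eq E1}
H_*(\kr_+,\Wh(N))\otimes\Bigwedge\kb_+\otimes\C_{-\rho(\kr_+)-\rho(\kb_+)}.
\end{equation}
The cycle $\omega\otimes v$ defines a nonzero element of \eqref{eq E1}, in top $\kr_+$-homology and in $\Bigwedge^0\kb_+$. It is enough to show that the highest weight $\tau_0$ occurs in no other degree.

By Kostant's computation of $\kr_+$-homology, an occurrence of $\tau_0$ gives an equality
\[
\tau+\rho_{\kr}=w(\tau'+\rho_{\kr})+\gamma_1+\cdots+\gamma_k.
\]
Here $\tau'$ is a type of $N$, $w\in W_{\kr}$, and $\gamma_1+\cdots+\gamma_k$ is a weight of $\Bigwedge^k\kb_+$. If $k=0$, then $\tau'=\tau$ and $w=1$, which corresponds to top degree. If $k>0$, then $p'=p(\tau)-\sum\gamma_i$ lies in $\Delta$, as one sees by interchanging the coefficients of $\gamma_i$ and $-\gamma_i$. We have $w(\tau'+\rho_{\kr})=y+p'$. Since $p'$ does not maximise $\ip{\cdot}{y}$ on $\Delta$, it is not the point closest to $y+p'$. So $|\beta(\tau')|<|y|$, a contradiction.
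\end{proof}

\subsection{The case $\beta=0$}

For $\mu\neq0$, let $C_{\mu}\subset F_{\mu}^*$ be the closed cone of extremal vectors. Its coordinate ring is $\cF=\bigoplus_{n\geq0}F_{n\mu}$.

\begin{proposition}\label{prop balanced}
Suppose that $\chi+\rho_{\kr}\in\Delta$. Let $Y$ be a nonzero quotient of $Q_{\chi}$ with infinitesimal character $\lambda$, and let $\mu\neq0$ be admissible for $\lambda$. Let $Y_n$ be the summand of $Y\otimes F_{n\mu}$ with generalised infinitesimal character $\lambda+n\mu$. Then there is a point
\[
x\in(\sff+B)\times(C_{\mu}\setminus\{0\}),
\]
whose $\bR$-orbit is closed in $A\times C_{\mu}$, with the following property. Every element of $Q_{\chi}\otimes F_{n\mu}$ whose symbol is nonzero at $x$ has nonzero image in $Y_n$.
\end{proposition}
\begin{proof}
By \eqref{eq adm}, we have $\ip{\mu}{\alpha}=a\ip{\lambda}{\alpha}$ for all roots $\alpha$ that are integral for $\lambda$. So translation from $\lambda$ to $\lambda+n\mu$ is an equivalence of categories \cite{BG}, and $Y_n\neq0$. Let $\tau$ be a type of $Y_n$ that minimises $|\beta(\tau)|$. We claim that $y=\beta(\tau)$ is zero.

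Suppose it is not, and let $[v]\neq0$ be as in Lemma \ref{lem bottom}. Let $\kz$ be the intersection of $\ks\cap\kt_{\R}$ with the centre of $\kg_0$. It contains $y$, and there are only finitely many possibilities for it. By \eqref{eq tau0}, $\kz$ acts on $[v]$ with weight $(\tau_0)_{\kz}=y$. In particular, $y$ lies in a fixed lattice, and $[v]$ has level $|y|^2$.

Since $\chi+\rho_{\kr}\in\Delta$, we have
\[
\ip{\chi_0}{y}=\ip{\chi+\rho_{\kr}}{y}-\max_{\Delta}\ip{\cdot}{y}\leq0.
\]
By exactness, $v$ lifts to a highest weight vector in $\Wh(Q_{\chi}\otimes F_{n\mu})$. So by Lemma \ref{lem Q}(b), the nonzero class $[v]\in\sH(Y\otimes F_{n\mu})$ comes from the part of $F_{n\mu}$ of level at least $|y|^2$. Filter that part by levels, and compare infinitesimal characters for $\kg_0$. We find $w,w'\in W$ and a weight $\nu$ of $F_{n\mu}$ such that
\[
w(\lambda+n\mu)=w'\lambda+\nu,\qquad (w(\lambda+n\mu))_{\kz}=y,\qquad\ip{\nu}{y}\geq|y|^2.
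\]
Lemma \ref{lem norm} gives $\nu=nw\mu$. The vector $(w\lambda)_{\kz}$ lies in a fixed lattice, so $(w\mu)_{\kz}=a(w\lambda)_{\kz}$ by \eqref{eq adm}. Hence $\nu_{\kz}=\frac{na}{1+na}y$, which contradicts $\ip{\nu}{y}\geq|y|^2$.

So every $Y_n$ has a type in $\Delta-\rho_{\kr}$. These types lie in one coset of the weight lattice, so one of them occurs for infinitely many $n$.

The kernel of the map $Q_{\chi}\otimes\cF\to\bigoplus_nY_n$ is stable under $\kg$. It is also stable under multiplication by $F_{\mu}$. Indeed, suppose that $\lambda+\nu+\nu'$ is conjugate to $\lambda+(n+1)\mu$, for weights $\nu$ of $F_{n\mu}$ and $\nu'$ of $F_{\mu}$. Then $\nu+\nu'=(n+1)\mu$ by Lemma \ref{lem norm}, so $\nu=n\mu$. It follows that, up to a character, $\bigoplus_n\gr(Y_n^{\bV})$ is a quotient algebra $\calR$ of $\C[B]\otimes\cF$.

By Hilbert's theorem, $\calR^{\bR}$ is finitely generated, and each isotypic component of $\calR$ is a finite module over it. One such component is nonzero for infinitely many $n$. So $\calR^{\bR}$ has an element of positive degree in $n$ that is not nilpotent. Let $x\in\Spec\calR$ be a point with closed orbit where this element is nonzero.
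\end{proof}

\subsection{Proof of Theorem \ref{thm transl}}

Take $y=\beta:=\beta(0)$. The distance to $\Delta$ is a convex function, invariant under $\pm W_{\kr}$. For dominant $\tau$, the point $\rho_{\kr}$ lies in the convex hull of $\pm W_{\kr}(\tau+\rho_{\kr})$. So $\tau=0$ minimises $|\beta(\tau)|$. By Lemma \ref{lem bottom}, the map $v\mapsto[v]$ is injective on $N^{\psi}$, for every module $N$. Its image has level $|\beta|^2$ by \eqref{eq tau0}. An element of $Z(\kg)$ that vanishes on $\beta+\beta^{\perp}$ is a multiple of $\beta-|\beta|^2$ in $Z(\kg_0)$. It therefore kills $[1]\in\sH(Q)$, which proves (a).

For (b), let $\eta\in N^{\psi}$ be the generator. Let $Y$ be a nonzero quotient of $U(\kg_0)[\eta]$ with an infinitesimal character, which we write as $\Lambda=\beta+\lambda$. Then $\lambda\perp\beta$, and $\Lambda$ represents the infinitesimal character of $N$. Let $\mu\perp\beta$ be admissible for $\lambda$. We may assume that $\mu\neq0$.

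By \eqref{eq tau0}, Proposition \ref{prop balanced} applies to the $\kg_0$-module $Y\otimes\C_{-\beta}$. The resulting point $x$ lies in $(\sff+B)\times(C_{\mu}\setminus\{0\})$. It is fixed by the one-parameter subgroup defined by $\beta$, and its orbit under the centraliser $\bR_0$ of that subgroup is closed. By Luna's criterion \cite{Luna}, its $\bR$-orbit is closed as well. This orbit does not meet $(\sff+B)\times\{0\}$. So there is a bihomogeneous invariant in
\[
(\C[B]\otimes\cF)^{\bR}=(\C[A]\otimes\cF)^{\bH},
\]
of positive degree in $n$, that is nonzero at $x$. Each of its powers is the symbol of an element $T\in(Q\otimes F)^{\psi}$, where $F=F_{n\mu}$. This gives infinitely many $n$.

By Lemma \ref{lem Q}(c) and Proposition \ref{prop balanced}, the class $[T\eta]$ comes from a class in $\sH(N\otimes F_{\geq0})$ whose component with generalised $\kg_0$-infinitesimal character $\Lambda+n\mu$ is nonzero. We will show that this character does not occur in $\sH(N\otimes F/F_{\geq0})$. By the long exact sequence, $[T\eta]$ then has a nonzero component with this character. Hence so does $T\eta$, which proves (b).

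If the character did occur, then $w\Lambda+\nu=\Lambda+n\mu$, for some $w\in W$ and a weight $\nu$ of $F$ with $\ip{\nu}{\beta}<0$. Set $\delta=w\Lambda-\Lambda=n\mu-\nu$. Then $\ip{\beta}{\delta}>0$. Also $\ip{\mu}{\delta}>0$, because $|\nu|\leq n|\mu|$. The vector $(w-1)\lambda$ lies in a fixed lattice, so $\mu-a\lambda$ is fixed by $w$ and orthogonal to $\delta$. Hence $\ip{\lambda}{\delta}>0$. This contradicts
\[
0=\ip{w\Lambda}{w\Lambda}-\ip{\Lambda}{\Lambda}=|\delta|^2+2\ip{\beta}{\delta}+2\ip{\lambda}{\delta}.
\]
\hfill$\square$

\section{Spectral measures}\label{sec spec}

From now on, $(H,\psi)$ is a real Whittaker datum with $H$ unimodular. Until Subsection \ref{sec proof}, we suppose that $G$ is connected. Let $H'$ be the identity component of $\ker\psi$, and set
\[
X=G/H',\qquad\bX=\bG/\bH'.
\]
The variety $\bX$ has an invariant volume form, and is therefore quasi-affine. Let $\calD$ be its algebra of global differential operators, and $\cA=\calD^{\bG}$. The algebra $\calD$ has countable dimension, and acts faithfully on $\C[\bX]$.

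If $\psi\neq0$, then $H^0/H'\cong\R$ acts properly on $X$ from the right, and we let $D_0\in\cA$ be the generator of this action. If $\psi=0$, then we set $D_0=1$. In either case, the powers of $D_0$ are injective on $L^2(X)$.

\subsection{Invariant differential operators}

Let $\ka\subset\kt_{\R}$ be the span of the highest weights $\gamma$ with $F_{\gamma}^{\bH'}\neq0$, and let $\kl$ be its centraliser in $\kg^{\C}$. Then $\rho-\rho_{\kl}\in\ka$, see Section 3 of \cite{HO}.

\begin{theorem}[Knop \cite{Knop}]
The elements of $\cA$ that are integral over $Z(\kg)$ form a central subalgebra $\cZ\cong\C[\ka^{\C}]^{W_X}$. Here $W_X<W$ fixes $\rho_{\kl}$, and acts on $\ka$ as a reflection group. An element $q\in\cZ$ acts on the $F_{\gamma}^*$-isotypic part of $\C[\bX]$ by the scalar $q(\gamma+\rho-\rho_{\kl})$.
\end{theorem}

Let $\km_{\lambda}\subset\cZ$ be the maximal ideal of $\lambda\in\ka^{\C}$. A function killed by $\km_{\lambda}$ has infinitesimal character $-\rho_{\kl}-\lambda$, which is conjugate to $\rho_{\kl}-\lambda$.

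For irreducible $F$, let $\calD_F$ be the $F^*$-isotypic part of $\calD$, and let $S_F$ be the set of weights of $F$ that lie in $\ka$. An element of $\calD_F$ changes the highest weight $\gamma$ by elements of $S_F$. Since $\C[\bX]$ is faithful, we find that for $T\in\calD_F$ and $p_j,q_j\in\cZ$,
\begin{equation}\label{eq bimod}
\sum_jq_jTp_j=0\quad\text{if}\quad\sum_jq_j(z+\nu)p_j(z)=0\ \text{ for all $z\in\ka$ and $\nu\in S_F$.}
\end{equation}
So if $\km_{\lambda}u=0$, then $Tu$ is a sum of generalised $\cZ$-eigenvectors $(Tu)_{\lambda+\nu}$, with $\nu\in S_F$.

Let $\tilde W$ be the finite group of isometries of $\kt_{\R}$ generated by $W$, by $-1$ and by the Cartan involution. We enlarge and rescale $\Theta$ so that it is $\tilde W$-invariant, contains a positive multiple of $\beta$ and a spanning set of $\ka^{\perp}$, and has integer inner products with $\beta$ and $\rho_{\kl}$. We also include the maps $1+s$, for $s\in\tilde W$, in \eqref{eq adm}, with a lattice that will appear in Lemma \ref{lem Langlands}.

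For $z\in\ka^{\C}$, set
\[
U(z)=\{\vartheta\in\Theta;\ \ip{z}{\vartheta}\in\Z\}^{\perp}\subset\ka.
\]
We call $L(z)=z+U(z)^{\C}$ a \emph{flat} with \emph{direction} $U(z)$. There are finitely many directions, and only finitely many flats meet a set on which $\re z$ is bounded. If $z$ lies in a flat $L$, then $L(z)\subset L$. We write $L^{\circ}=\{z;\ L(z)=L\}$.

\begin{proposition}\label{prop ideal}
Let $\lambda\in\ka^{\C}$. Suppose that either
\begin{enumerate}
\item[(i)] $\mu$ is an integral weight in $U(\lambda)$; or
\item[(ii)] $\lambda$ is rational, and $\mu=a\lambda$ for a sufficiently divisible integer $a>0$.
\end{enumerate}
Let $n_0\geq1$, and choose elements $q_n\in\cZ$ with $q_n(\lambda+n\mu)\neq0$. Then for some $k$,
\[
D_0^k\in\km_{\lambda}\cA+\sum_{n\geq n_0}\bigl(\calD\,q_n\calD_{F_{n\mu}}\bigr)^{\bG}.
\]
\end{proposition}
\begin{proof}
Let $Q'=U(\kg)/U(\kg)\kh'$. Evaluation at the base point identifies $\Hom_{\bG}(F^*,\calD)$ with $\Hom_{\kg}(Q',Q'\otimes F)$, reversing the order of composition. The endomorphism of $Q'$ defined by $p\in Z(\kg)$ corresponds to $p(\rho_{\kl}+\cdot)\in\cZ$.

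Suppose that $\psi\neq0$, and normalise $D_0$ so that $Q=Q'/(D_0-1)Q'$. The module $Q'\otimes F$ is graded by $\sh$, and $D_0$ is injective on it, of degree two. So homomorphisms $Q\to Q\otimes F$ can be homogenised: the even and odd parts of such a map lift to homogeneous maps $Q'\to Q'\otimes F$ that commute with $D_0$. Likewise, identities between compositions of such maps lift, up to powers of $D_0$. The algebra $\cZ$ has degree zero and commutes with $D_0$. So it acts on $Q$, and hence on $N^{\psi}$ for every module $N$, and \eqref{eq bimod} holds on $(Q\otimes F)^{\psi}$. It therefore suffices to prove the claim for $Q$, with $1$ in place of $D_0^k$. If $\psi=0$, then $Q=Q'$, and the same is true.

An element of $Z(\kg)$ that kills $Q$ also kills $Q'$. So Theorem \ref{thm transl}(a) implies that $\rho_{\kl}\in W(\beta+\beta^{\perp})$, and hence that $|\rho_{\kl}|\geq|\beta|$.

Let $N$ be the quotient of $Q$ by $\km_{\lambda}Q$ and by the images of the maps $Q\otimes F_{n\mu}^*\to Q$ adjoint to the elements of $q_n(Q\otimes F_{n\mu})^{\psi}$, for $n\geq n_0$. If $N=0$, then the claim follows from exactness of $N\mapsto N^{\psi}$. So suppose that $N\neq0$. Its infinitesimal character is $\Lambda=\rho_{\kl}+\lambda$. Since $q_n$ kills $(N\otimes F_{n\mu})^{\psi}$, we obtain a contradiction if we show that $\lambda+n\mu$ is an eigenvalue of $\cZ$ on this space, for some $n\geq n_0$.

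Let $w\Lambda=\beta+\lambda_1$ be the representative in Theorem \ref{thm transl}(b). In case (i), $\mu_1=w\mu$ is orthogonal to $\beta$ and admissible for $\lambda_1$, with $a=0$. In case (ii), we take $\mu_1=a\lambda_1$. By that theorem and \eqref{eq bimod}, there are $n\geq n_0$ and a weight $\nu$ of $F_{n\mu_1}$ such that $\lambda+\nu$ is an eigenvalue of $\cZ$ on $(N\otimes F_{n\mu_1})^{\psi}$, and
\[
\Lambda+\nu\in W(\beta+\lambda_1+n\mu_1).
\]
In case (i), Lemma \ref{lem norm} gives $\nu=n\mu$. In case (ii), taking norms gives
\[
2\ip{\lambda}{\nu}+|\nu|^2=(2na+n^2a^2)|\lambda_1|^2.
\]
Here $|\nu|\leq na|\lambda_1|$, and $|\lambda|\leq|\lambda_1|$ because $|\rho_{\kl}|\geq|\beta|$. So again $\nu=n\mu$, and this weight is extremal. In both cases $F_{n\mu_1}=F_{n\mu}$, and we are done.
\end{proof}

\subsection{A difference equation}

Let $\calS(G)$ and $\calS(X)$ be the Schwartz spaces of the Nash manifolds $G$ and $X$, see \cite{AG}. Integration over $H'$ maps $\calS(G)$ onto $\calS(X)$. Let $\cE\subset\calS(X)$ be the image of the dense subspace $\C[\bG]\exp(-\tr(g^Tg))$. Then $\cE$ is a dense $\calD$-submodule of countable dimension. It consists of $K$-finite analytic vectors in $L^2(X)$.

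\begin{lemma}
There is a $G$-invariant projection-valued measure $\sP$ on $\ka^{\C}/W_X$, acting on $L^2(X)$, such that
\[
qf=\int q\,d\sP f,\qquad(\sP(\cdot)Df,g)=(\sP(\cdot)f,D^*g),
\]
for all $q\in\cZ$, $D\in\cA$ and $f,g\in\calS(X)$.
\end{lemma}
\begin{proof}
Let $\sP'$ be the spectral measure of $Z(\kg)$. The equality $(xDf,g)=(xf,D^*g)$ holds for $x\in G$, and hence for $x=\sP'(\cdot)$. Taking Radon--Nikodym derivatives, we obtain a positive semidefinite form on $\cE$ for almost every infinitesimal character, with respect to which $D^*$ is adjoint to $D$. On the quotient of $\cE$ by the null space of this form, $\cZ$ acts through a finite-dimensional commutative $*$-algebra. So this quotient is an orthogonal sum of eigenspaces. The projections onto them are given by elements of $\cZ$ that depend measurably on the character, and they refine $\sP'$ to $\sP$. The identities extend from $\cE$ by continuity.
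\end{proof}

We write $\sP_{\lambda}$ for the value of $\sP$ on the orbit of $\lambda$. Let $m_{f,g}$ be the $W_X$-invariant measure on $\ka^{\C}$ with image $(\sP(\cdot)f,g)$. For a measure $m$ on $\ka^{\C}$ and $t\in\ka$, we set
\[
\hat m(t)=\int e^{\ip{z}{t}}\,dm(z).
\]

\begin{lemma}\label{lem Langlands}
If $f$ is $K$-finite, then $\re z$ is bounded on the support of $m_{f,g}$, by a constant depending only on the $K$-types of $f$. Furthermore, $\sP$-almost every $z$ has the following properties, where $U=U(z)$. First, $|\re z_U|\leq|\rho|$. Second, $\bar z_U=sz_U$ for some $s\in\tilde W$ that preserves $U$.
\end{lemma}
\begin{proof}
For almost every $z$, the point $\Lambda=\rho_{\kl}+z$ is the infinitesimal character of an irreducible unitary representation. Hence $\bar\Lambda=s\Lambda$ for some $s\in\tilde W$. This element $s$ preserves $U$, because $\Lambda$, $\bar\Lambda$ and $z$ are integral on the same elements of $\Theta$.

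By the Langlands classification \cite{Knapp}, there is an involution $s'\in\tilde W$ with the following properties. The discrete parameter $\frac12(1+s')\Lambda$ lies in a fixed lattice, and is bounded in terms of any $K$-type of the representation. The continuous parameter $\frac12(1-s')\Lambda$ has real part of length at most $|\rho|$, because matrix coefficients are bounded. This gives the first claim. Our choice of $\Theta$ implies that $s'=-1$ on $U$, so $|\re z_U|\leq|\rho|$.
\end{proof}

The Casimir element acts by $\ip{z}{z}$ plus a constant. So for $f\in\cE$, analyticity implies that $e^{\varepsilon|z|}$ is integrable with respect to $m_{f,g}$, for some $\varepsilon>0$.

For a function $r$ on $\ka^{\C}$, write $\Tr(r)=\sum_{w\in W_X}r\circ w$, and $r^{\nu}(z)=r(z-\nu)$. Let $W_{\nu}$ be the stabiliser of $\nu$ in $W_X$. Let $\varpi$ be the product of the linear forms defining the reflections in $W_X$, and $\varpi_{\nu}$ the product for the reflections outside $W_{\nu}$.

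\begin{lemma}\label{lem shift}
Let $\lambda\in\ka^{\C}$ and $\nu\in S_F$. Suppose that for all $w\in W_X$,
\begin{equation}\label{eq sep}
w(\lambda+\nu)-\lambda\in S_F\quad\Rightarrow\quad w\lambda=\lambda.
\end{equation}
Then there are rational functions $c_i$, with $\varpi_{\nu}c_i$ polynomial, and $\bG$-equivariant linear maps $T\mapsto T_i$ and $T\mapsto T_i'$ on $\calD_F$, with the following properties.
\begin{enumerate}
\item[(a)] For all polynomials $p$,
\[
T[p]:=\sum_iT_i\Tr(c_ip)=\sum_i\Tr(c_ip^{\nu})T_i'.
\]
\item[(b)] Suppose that $p(\lambda)\neq0$, and that $p$ vanishes at the other points of $W_X\lambda$. Then $T[p]\in qT+\calD_F\km_{\lambda}$, for an element $q\in\cZ$ independent of $T$, with $q(\lambda+\nu)\neq0$.
\item[(c)] Let $r(z)=p(z)e^{\ip{z}{t}}$, for a polynomial $p$ and $t\in\ka$. For all $K$-finite $f,g\in\calS(X)$,
\begin{equation}\label{eq diff}
\sum_i\int\Tr(c_ir)\,dm_{f,T_i^*g}=\sum_i\int\Tr(c_ir^{\nu})\,dm_{T_i'f,g}.
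\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tilde{\calR}=\C[\ka^{\C}\times S_F]^{W_X}$. Let $\calR$ be the subalgebra spanned by the functions $(z,\nu')\mapsto q(z+\nu')q'(z)$, for $q,q'\in\cZ$. Then $\tilde{\calR}$ is finite over $\calR$, and $\calR$ acts on $\calD_F$ by \eqref{eq bimod}.

By \eqref{eq sep}, the orbit of $(\lambda,\nu)$ is the only point of $\Spec\tilde{\calR}$ over its image in $\Spec\calR$. Also by \eqref{eq sep}, the stabiliser of $\lambda+\nu$ lies in $W_{\nu}$. So the map $\ka^{\C}/W_{\nu}\to\ka^{\C}/W_X$ given by $z\mapsto z+\nu$ is unramified at $\lambda$. Nakayama's lemma now gives an element $b\in\calR$ with $b(\lambda,\nu)\neq0$ and $b\tilde{\calR}\subset\calR$. Define
\[
T[p]=(b\tilde p)\cdot T,\qquad\text{where}\quad\tilde p(z,\nu')=\sum_{w\nu'=\nu}p(wz).
\]
Then (b) holds, and $T[pq]=T[p]q$ and $T[pq^{-\nu}]=qT[p]$ for $q\in\cZ$.

Let $\{b_i\}$ be a basis of $\C[\ka^{\C}]^{W_{\nu}}$ over $\cZ$, and let $\{c_i\}$ be the dual basis for the trace form. The different of this extension is $\varpi_{\nu}$, so $\varpi_{\nu}c_i$ is a polynomial. The operator $T[p]$ depends only on the $W_{\nu}$-average of $p$, and translation by $\nu$ commutes with $W_{\nu}$. So (a) holds with $T_i=T[b_i]/|W_{\nu}|$ and $T_i'=T[b_i^{-\nu}]/|W_{\nu}|$.

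For $f,g\in\cE$, both sides of \eqref{eq diff} are real analytic in $t\in\ka$, by the exponential moment bound above. Their Taylor series at zero agree by (a). The general case follows by continuity.
\end{proof}

If $p$ is divisible by $\varpi_{\nu}(z)\varpi_{\nu}(z+\nu)$, then \eqref{eq diff} states that the measures
\begin{equation}\label{eq m1m2}
m_1=\sum_ipc_i\,m_{f,T_i^*g},\qquad m_2=\sum_ip^{\nu}c_i\,m_{T_i'f,g}
\end{equation}
satisfy
\begin{equation}\label{eq Laplace}
\hat m_1(t)=e^{-\ip{\nu}{t}}\hat m_2(t).
\end{equation}

\begin{remark}\label{rem etale}
Let $\lambda$ and $\mu$ be as in Proposition \ref{prop ideal}, and take $\nu=n\mu$ and $F=F_{\nu}$. By Lemma \ref{lem norm}, condition \eqref{eq sep} holds, and the stabilisers of $\lambda$ and $\lambda+\nu$ both fix $\nu$. So $\varpi_{\nu}(\lambda)\varpi_{\nu}(\lambda+\nu)\neq0$. We may then take $p=\varpi_{\nu}(z)\varpi_{\nu}(z+\nu)p'$, where $p'$ is nonzero at $\lambda$, and vanishes at the other points of $W_X\lambda$ and of $W_X(\lambda+\nu)-\nu$. Both Lemma \ref{lem shift}(b) and \eqref{eq Laplace} apply to such a polynomial $p$.
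\end{remark}

\subsection{Real parts of the spectrum}

\begin{proposition}\label{prop real}
For $\sP$-almost every $z$, we have $\re z\perp U(z)$.
\end{proposition}

\begin{lemma}\label{lem unique}
Let $U$ be a Euclidean space, and $\Gamma$ a finite group of linear isometries containing $-1$. Let $m$ be a finite complex measure on $\{z\in U^{\C};\ \bar z\in\Gamma z,\ |\re z|\leq C\}$. If $\hat m$ is bounded on $U$, then $m$ is carried by $iU$.
\end{lemma}
\begin{proof}
Let $m'$ be the tempered distribution on $iU$ with Fourier transform $\hat m$. Let $r$ be a polynomial. For $\re c>0$, the function $r(z)e^{c\ip{z}{z}}$ is a Gaussian superposition of the functions $e^{\ip{z}{t}}$. So $m$ and $m'$ agree on it. The function $\ip{z}{z}$ is real and proper on both supports. By Fourier inversion along the line $\re c=1$, we find that $m$ and $m'$ agree on $r(z)\varphi(\ip{z}{z})$, for all $\varphi\in C_c^{\infty}(\R)$.

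Let $I\colon U^{\C}\to\C^k$ be given by real generators of the $\Gamma$-invariant polynomials. This map is proper, has finite fibres, and is real on both supports. By Weierstrass approximation, $m$ and $m'$ agree on $r\cdot(\varphi\circ I)$, for all $\varphi\in C_c^{\infty}(\R^k)$. Now take $\varphi$ supported outside the closed set $I(iU)$, whose inverse image is $iU$. Since $r$ is arbitrary, it follows that $m$ vanishes outside $iU$.
\end{proof}

\begin{proofof}{Proposition \ref{prop real}}
Let $L$ be a flat with direction $U\neq0$, and let $S=\{z\in L^{\circ};\ \re z_U\neq0\}$. We show that $S$ is a null set. By descending induction, we may assume the corresponding statement for all flats that strictly contain $L$.

For $\alpha=\sum_jD_j\otimes p_j\in\cA\otimes\C[\ka^{\C}]$, set $m^{\alpha}_{f,g}=\sum_jp_jm_{D_jf,g}$. Let $J_{\nu}$ be the set of $\alpha$ with the following property: for all $f,g\in\cE$, we have
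\[
\hat m^{\alpha}_{f,g}(t)=e^{-\ip{\nu}{t}}\hat m'(t),
\]
where $m'$ is a finite combination of measures $m_{f',g'}$, for $f',g'\in\cE$, with polynomial coefficients. This set is a two-sided ideal. Choose a basis of $U$ consisting of integral weights that have integer inner products with $\Theta$. Let $\mu$ run over these basis vectors and their negatives. Choose $n_0$ such that $\max_{\mu}n_0\ip{\mu}{t}\geq|\rho||t|$ for all $t\in U$, and set
\[
J=\bigcap_{\mu}\sum_{n\geq n_0}J_{n\mu}.
\]

\emph{First, for every $\lambda\in L^{\circ}$, the image of $J$ in $\cA/\km_{\lambda}\cA$ under evaluation at $\lambda$ contains a power of $D_0$.} Let $\nu=n\mu$, and let $p$ be as in Remark \ref{rem etale}. Let $\sum_jE^j\otimes T^j\in\calD\otimes\calD_{F_{\nu}}$ be invariant. By \eqref{eq Laplace}, the element $\sum_{i,j}E^jT^j_i\otimes pc_i$ lies in $J_{\nu}$. By Lemma \ref{lem shift}(b), its value at $\lambda$ is a nonzero multiple of $\sum_jE^jqT^j$, where $q(\lambda+\nu)\neq0$. So by Proposition \ref{prop ideal}, the image of $\sum_nJ_{n\mu}$ contains a power of $D_0$. Now take the product over $\mu$.

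\emph{Second, $m^{\alpha}_{f,g}$ vanishes on $S$ for all $\alpha\in J$.} For each $\mu$ and each polynomial $r$, differentiation in $t$ gives a finite sum
\[
\int r(z)e^{\ip{z}{t}}\,dm^{\alpha}_{f,g}=\sum_{n\geq n_0}\int r(z-n\mu)e^{\ip{z-n\mu}{t}}\,dm'_{n,\mu}.
\]
Finitely many flats meet the supports of these measures. Translation by $\mu$ permutes the flats, and preserves those that contain $L$. A flat that does not contain $L$ is disjoint from $L^{\circ}$. So we can choose $r$, nonzero at any given point of $L^{\circ}$, such that only points $z$ with $L(z)\supset L$ contribute to these integrals. At almost all such points, $|\re z_U|\leq|\rho|$ by Lemma \ref{lem Langlands}. Choosing $\mu$ according to $t$, we see that the left hand side is bounded for $t\in U$.

By the induction hypothesis, the points outside $S$ have $z_U\in iU$, so their contribution is bounded too. Hence so is the contribution from $S$. The map $z\mapsto z_U$ is injective on $L$. So Lemmas \ref{lem Langlands} and \ref{lem unique} show that $rm^{\alpha}_{f,g}$ vanishes on $S$.

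Finally, fix $f\in\cE$. The Radon--Nikodym derivatives of the measures $m_{Df,f}$ with respect to $m_{f,f}$ define a state $\omega_z$ on $\cA/\km_z\cA$, for almost every $z$. For almost every $z\in S$, this state kills the image of $J$. So it kills $(D_0^*D_0)^k$ for some $k$. The Cauchy--Schwarz inequality then gives $\omega_z(D_0^*D_0)=0$. Hence $m_{D_0f,D_0f}(S)=0$. Since $D_0\cE$ is dense in $L^2(X)$, the set $S$ is null.
\end{proofof}

For a flat $L$ with direction $U$, we call $\{z\in L;\ \re z\perp U\}$ the \emph{axis} of $L$. The real part is constant on it, and equals $\re z-(\re z)_U$ for any $z\in L$. Proposition \ref{prop real} implies that for $K$-finite $f$, the measure $m_{f,g}$ is carried by finitely many axes, which depend only on the $K$-types of $f$.

\section{The discrete series}

The space $\sP_{\lambda}\cE$ is a direct sum of irreducible unitary $(\kg,K)$-modules. We say that these have \emph{parameter} $\lambda$. Every discrete series representation of $L^2(X)$ has a parameter. We write $\pi\prec_c\pi'$ if $\pi$ embeds in $\pi'\otimes F$, for some $F$ whose weights have length at most $c$.

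\subsection{Translation along a ray}

\begin{proposition}\label{prop ray}
Let $\pi$ have parameter $\lambda$. Then $\lambda\in\ka$ is rational. For arbitrarily large integers $c$, there is a representation $\pi'$ with parameter $(1+c)\lambda$ such that $\pi\prec_{c|\lambda|}\pi'$.
\end{proposition}
\begin{proof}
By Proposition \ref{prop real}, $x=\re\lambda$ is orthogonal to $U(\lambda)$. Let $\mu$ be as in either case of Proposition \ref{prop ideal}, and let $\nu=n\mu$. We claim that
\begin{equation}\label{eq transport}
(Tu)_{\lambda+\nu}\in\sP_{\lambda+\nu}\cE\qquad\text{for all $u\in\sP_{\lambda}\cE$ and $T\in\calD_{F_{\nu}}$.}
\end{equation}

Write $u=\sP_{\lambda}f$, and let $g\in\cE$. Consider the measures \eqref{eq m1m2}, with $p$ as in Remark \ref{rem etale}. We may choose $p$, independently of $g$, so that $m_1$ is carried by axes of flats through $\lambda$, and $m_2$ by axes of flats through $\lambda+\nu$. Let $m$ be $m_1$ minus the translate of $m_2$ by $-\nu$. Then $\hat m=0$. The real parts of the points in the support of $m$ are of the form
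\[
x-x_U\quad\text{or}\quad x-(x+\nu)_U,
\]
for directions $U\supset U(\lambda)$. Set $t=x+\nu$. In both cases of Proposition \ref{prop ideal},
\[
\ip{x_U}{t}\geq|x_U|^2,\qquad\ip{(x+\nu)_U}{t}=|(x+\nu)_U|^2.
\]
So every real part other than $x$ has a strictly smaller inner product with $t$.

Let $m_x$ be the part of $m$ on $x+i\ka$, viewed as a measure on $\ka$. It follows that for every $t_0\in\ka$, the Fourier transform of $m_x$ at $t_0+st$ tends to zero as $s\to\infty$. Averaging over $s$ against characters of $\R$, we see that $m_x$ vanishes on every level set of $\ip{\cdot}{t}$. In particular, $m(\{\lambda\})=0$. By Lemma \ref{lem shift}(a), this means that
\[
T[p]u=\sP_{\lambda+\nu}T[p]f.
\]
By Lemma \ref{lem shift}(b), $(Tu)_{\lambda+\nu}$ lies in $\cZ\,T[p]u$. This proves \eqref{eq transport}.

Now let $u\neq0$ lie in a copy of $\pi$. Choose $q_n$ so that it kills all generalised eigenspaces in $\calD_{F_{n\mu}}u$, except the one for $\lambda+n\mu$. Since $D_0^ku\neq0$ for all $k$, Proposition \ref{prop ideal} shows that $(Tu)_{\lambda+n\mu}\neq0$ for some $T\in\calD_{F_{n\mu}}$, for arbitrarily large $n$. By \eqref{eq transport}, we obtain a nonzero homomorphism
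\[
\pi\otimes F_{n\mu}^*\to\sP_{\lambda+n\mu}\cE.
\]
If $U(\lambda)\neq0$, then we may take $\mu\neq0$ in $U(\lambda)$, with integer inner products with $\Theta$. Then $\sP_{\lambda+n\mu}=0$ by Proposition \ref{prop real}, a contradiction. So $U(\lambda)=0$, and $\lambda$ is rational. Case (ii) now gives the result.
\end{proof}

\subsection{A decay estimate}

If $\lambda$ is fixed by a reflection, then the poles of the functions $c_i$ obstruct the above argument in directions transverse to the wall. To move in those directions, we need some decay.

Choose a $K$-invariant rational function $\sigma$ on $\bX$ that is regular on an affine open set containing $\bX(\R)$, and is proper and at least one on $X$. To construct it, embed $\bX$ equivariantly in a vector space. Then take $1+\|x\|^2+1/\sum_jh_j(x)^2$, for suitable real equations $h_j$ of the boundary. Every operator in $\calD$ is a combination of elements of $U(\kg)$, with coefficients bounded by powers of $\sigma$.

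\begin{proposition}\label{prop decay}
For every $u\in\sP_{\lambda}\cE$, there is an $\varepsilon>0$ such that $\sigma^{\varepsilon}u\in L^2(X)$.
\end{proposition}

The proof is based on the following analogue of the holonomicity of characters \cite{HK}. Let $\chi$ be a character of $Z(\kg)$. Let $\kappa$ be the Schwartz kernel of the projection onto the $\chi$-eigenspace in $L^2(X)$, pulled back to a tempered distribution on $G\times G$.

\begin{lemma}\label{lem holonomic}
The distribution $\kappa$ generates a holonomic $\calD(\bG\times\bG)$-module.
\end{lemma}
\begin{proof}
We work with modules over $\calD_Y\otimes Z(\kg)$, for smooth varieties $Y$, where $Z(\kg)$ serves as a ring of parameters. A coherent module is \emph{relative holonomic} if its characteristic variety lies in the product of a conic Lagrangian subvariety of $T^*Y$ with $\Spec Z(\kg)$. This property passes to subquotients, and to the cohomology of proper direct images \cite{MFS}. The same therefore holds for unions of relative holonomic modules, which we call \emph{tame}.

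Let $Y=\bG\times\bG\times\bH'$, and define $\phi\colon Y\to\bG$ by $\phi(g_1,g_2,h)=g_1hg_2^{-1}$. Let $\mathbf T$ be the maximal torus of $\bG$. Over a nonempty affine open subset of $Y$, the fibre product $Y\times_{\mathbf T/W}\mathbf T$ is a finite \'etale cover $Y'$, on which the map $t\colon Y'\to\mathbf T$ takes regular values. For a variable $\Lambda\in\kt$, consider the module $\cM_1=\C[Y'][\Lambda]\,t^{\Lambda}$ on $Y$. Let $\cM$ be its submodule generated by
\[
e_{\Lambda}=t^{\Lambda-\rho}\prod_{\alpha>0}(1-t^{-\alpha})^{-1}.
\]

Let $j\colon Y\to\bar Y$ be the inclusion obtained from a smooth compactification of $\bH'$. Compactify $Y'$ over $\bar Y$, with a normal crossing boundary. The extension of $\cM_1$ with poles along this boundary is tame, because in local coordinates it is generated by monomials whose exponents are affine in $\Lambda$. Its proper direct image $j_*\cM_1$ is then tame, and so is the submodule $j_*\cM$. Taking the direct image to $\bG\times\bG$, we find that $\cM/\kh'\cM$ is tame. Here $\kh'$ acts by invariant vector fields on the last factor of $Y$. So the submodule $\cM'$ generated by the class of $e_{\Lambda}$ is relative holonomic, and $\cM'/(\ker\chi)\cM'$ is holonomic. We will show that the module generated by $\kappa$ is a quotient of the latter module.

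Suppose that $\sum_kE_k\otimes p_k$ kills the class of $e_{\Lambda}$, with $E_k\in\calD(\bG\times\bG)$ and $p_k\in Z(\kg)$. After adding an element of $\kh'\calD(Y)\otimes Z(\kg)$, we obtain an operator that kills $e_{\Lambda}$. Replace the parameters in $Z(\kg)$ by their action on the variable $g_1$. By Weyl's character formula, the sum of $e_{\gamma+\rho}$ over the sheets of $Y'$ is the pullback of the character of $F_{\gamma}$. So we obtain an operator
\[
E\in\sum_kE_kp_k+\kh'\calD(Y)
\]
that kills the pullbacks of all irreducible characters along $\phi$.

In the coordinates $(\phi,g_2,h)$, this says that finitely many operators on $\bG$ kill all characters. By the Peter--Weyl theorem, they kill $p\delta_1$ on the compact real form, for every $p\in Z(\kg)$. The module of distributions supported at $1$ is the same for all real forms. So $E$ kills $\phi^*(p\delta_1)$ on $G\times G\times H'$. Integrating over $H'$, we obtain $\sum_kE_k\kappa_{p_kp}=0$, where $\kappa_p$ is the pulled back kernel of the operator $p$ on $X$.

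Pair this equality with a product of two functions in $\C[\bG]\exp(-\tr(g^Tg))$. It then states that a certain finite combination of spectral measures for $Z(\kg)$, of vectors in $\cE$, integrates every $p$ to zero. The $W$-invariant lift of that combination to $\kt$ has exponential moments, so its Laplace transform is zero. By Lemma \ref{lem unique} and injectivity of the Fourier transform, the combination is zero. Its mass at $\chi$ is the value of $\sum_k\chi(p_k)E_k\kappa$ on the test function we started with. So this distribution is zero, as required.
\end{proof}

\begin{proofof}{Proposition \ref{prop decay}}
The projection $\sP_{\lambda}$ is the composition of an element of $\cZ$ with the projection onto an eigenspace of $Z(\kg)$. So $u$ is the integral of $\kappa$ against a polynomial times a Gaussian. Holonomicity is preserved by products and integration \cite{Bernstein}, so the smooth functions $u$ and $|u|^2$ are holonomic. All $U(\kg)$-derivatives of $u$ lie in $L^2(X)$.

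We now use Bernstein's argument. Over the field $\C(s)$, the module generated by the functions $|u|^2\sigma^{-s-j}$, for $j\geq0$, is holonomic. So its top de Rham cohomology is finite-dimensional. Hence the function
\[
s\mapsto\int_X|u|^2\sigma^{-s}\,dx
\]
satisfies a nonzero linear difference equation with polynomial coefficients, and extends meromorphically to $\C$. It is bounded for $\re s>0$, so it is holomorphic at zero. By Landau's theorem on Laplace transforms of positive measures, the integral converges for some $s<0$.
\end{proofof}

\subsection{Leaving the walls}

Call $\lambda'\in\ka$ \emph{generic} if it satisfies the following conditions:
\begin{itemize}
\item $\lambda'_U\neq0$ for all nonzero directions $U$;
\item every element of $\tilde W$ that fixes $\lambda'$ fixes $\ka$ pointwise;
\item $\lambda'\in w\ka$, for $w\in W$, only if $w\ka=\ka$.
\end{itemize}
These hold outside finitely many proper linear subspaces. A generic element has centraliser $\kl$.

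\begin{proposition}\label{prop wall}
There is a constant $C$ with the following property. Let $\lambda_0\in\ka$, and let $c$ be large enough, depending on $\lambda_0$. If $\pi$ has parameter $\lambda=c\lambda_0$, then $\pi\prec_C\pi'$ for a representation $\pi'$ with a generic parameter $\lambda'$, such that $|\lambda'-\lambda|\leq C$.
\end{proposition}
\begin{proof}
Let $u\neq0$ lie in a copy of $\pi$ in $\sP_{\lambda}\cE$. By \eqref{eq bimod}, the operator $\prod_{\nu\in S_F}(q-q(\lambda+\nu))$ kills $\calD_Fu$, for every $q\in\cZ$. So $(q-q(\lambda+\nu))^{|W_X|}$ kills $(Tu)_{\lambda+\nu}$. This is clear if $q$ separates the orbits involved, and follows for all $q$ by density.

Choose a nonzero $q\in\cZ$ that vanishes at all nongeneric points. Choose a finite-dimensional $\bG$-submodule of $\C[\bX]$ that realises all jets up to the order of $q^{|W_X|}$, at every point. Since $q^{|W_X|}$ is a nonzero differential operator, we have $q^{|W_X|}(Tu)\neq0$ for some function $T$ in an irreducible summand $F^*$ of this submodule. So $(Tu)_{\lambda'}\neq0$ for a generic point $\lambda'=\lambda+\nu$, with $\nu\in S_F$. The weights of $F$ are bounded by a constant $C$ that does not depend on $\lambda$. For large $c$, condition \eqref{eq sep} holds, and
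\begin{equation}\label{eq deep}
\ip{\lambda_U}{\lambda'}\geq0\quad\text{for all directions $U$.}
\end{equation}

We claim that for all $u\in\sP_{\lambda}\cE$, $T\in\calD_F$ and $g\in\cE$,
\begin{equation}\label{eq orth}
\sP_{\lambda'}g=0\quad\Rightarrow\quad((Tu)_{\lambda'},g)=0.
\end{equation}
This gives a nonzero invariant sesquilinear pairing between $\pi\otimes F^*$ and $\sP_{\lambda'}\cE$, which proves the proposition.

To prove \eqref{eq orth}, we apply \eqref{eq diff} to the functions
\[
r_s(z)=p(z)e^{s\ip{z-\lambda}{\lambda'}},\qquad f=u_R:=\varphi(e^{-R}\sigma)u.
\]
Here $s,R\geq1$, and $\varphi\in C_c^{\infty}(\R)$ equals one near zero. The functions $u_R$ have the same $K$-types as $u$. So all measures that occur are carried by the axes of a fixed finite $W_X$-invariant set of flats. We choose $p$ such that
\begin{itemize}
\item $p(\lambda)\neq0$, and $p$ vanishes to high order at the other points of $W_X\lambda$, and on those of these flats that miss $\lambda$;
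\item $p^{\nu}$ is divisible by $\varpi$, and $p^{\nu}/\varpi$ vanishes on those of these flats that miss $\lambda'$.
\end{itemize}
This is possible because $\varpi(\lambda')\neq0$. By Proposition \ref{prop decay}, there are $\varepsilon,b>0$ such that
\[
\|u-u_R\|=O(e^{-\varepsilon R}),\qquad\|T_i'u_R\|=O(e^{bR}).
\]

On the right hand side of \eqref{eq diff}, only flats through $\lambda'$ contribute. The point $\lambda'$ itself does not, because $\sP_{\lambda'}g=0$. On the axis of a flat through $\lambda'$ with direction $U\neq0$, the exponential in $r_s^{\nu}$ has absolute value $e^{-s|\lambda'_U|^2}$. Since $\lambda'$ is generic, the right hand side is $O(e^{bR-\delta s})$, for some $\delta>0$.

For the left hand side, we claim that on our axes, for some $k$,
\begin{equation}\label{eq poly}
|\Tr(c_ir_s)(z)|=O\bigl(s^k(1+|z|)^k\bigr).
\end{equation}
Group the terms in the trace according to the real part $x$ of $wz$, which takes finitely many values. The factors of $\varpi$ that do not vanish at $x$ are bounded below on $x+i\ka$. So, up to a bounded factor, each group is a divided difference of $\varpi c_ir_s$ for the reflection group $W_x$. If $\ip{x-\lambda}{\lambda'}\leq0$, then we bound it by derivatives of $\varpi c_ir_s$ on the convex hull of a $W_x$-orbit in $x+i\ka$. That gives \eqref{eq poly} for this group. If $\ip{x-\lambda}{\lambda'}>0$, then by \eqref{eq deep}, $x$ is not the real part of the axis of a flat through $\lambda$. Then $p$ vanishes to high order at all points in the group, and its contribution is zero.

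By \eqref{eq poly}, replacing $u_R$ by $u$ changes the left hand side by $O(s^ke^{-\varepsilon R})$. It then becomes
\[
\ell(s)=\sum_i\Tr(c_ir_s)(\lambda)\,(T_iu,g).
\]
This depends only on a finite jet of $r_s$ at $\lambda$, so it is a polynomial in $s$. Taking $s=2bR/\delta$ and letting $R\to\infty$, we find that $\ell(s)\to0$. Hence $(T[p]u,g)=\ell(0)=0$. By Lemma \ref{lem shift}(b), $(Tu)_{\lambda'}$ lies in $\cZ\,T[p]u$. The kernel of $\sP_{\lambda'}$ in $\cE$ is stable under $\cZ$, so \eqref{eq orth} follows.
\end{proof}

\subsection{Generic parameters}

We recall the results of Harris and Oshima that we need. They hold for all $G$, and for every closed unimodular subgroup $H'$ with algebraic Lie algebra. To a semisimple orbit $G\cdot\xi\subset i\kg^*$ in the good range, together with a suitable character, they attach a representation with infinitesimal character $\xi+\rho_{\kg_{\xi}}$. If $G$ is connected and $i\xi$ is elliptic, then this is a representation $\pi(\kq,\xi)$, with $\kq$ the parabolic subalgebra defined by $\xi$.

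\begin{theorem}[\cite{HO}, Theorems 1.2, 1.4, 1.5 and 1.7; part (a) is due to Knop]\label{thm HO}
\
\begin{enumerate}
\item[(a)] The sets $\bG\cdot(\kh'^{\perp})^{\C}$ and $\bG\cdot\ka^{\C}$ have the same closure.
\item[(b)] If \eqref{eq crit} holds for $\kh'\neq\kg$, then $L^2(G/H')$ has infinitely many inequivalent discrete series representations.
\item[(c)] There is a $d>0$ with the following property. Every $\pi$ in the support of $L^2(G/H')$ is either attached to an orbit whose complexified stabiliser is conjugate to $\kl$, or its infinitesimal character has a representative $\Lambda\in\rho_{\kl}+\ka^{\C}$ with $|\ip{\Lambda}{\alpha}|<d$ for some root $\alpha$ outside $\kl$.
\item[(d)] Consider the orbits as in (c) that are attached to representations in this support. If an element of the asymptotic cone of their union has complexified stabiliser conjugate to $\kl$, then it lies in the closure of $iG\cdot\kh'^{\perp}$.
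\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop X}
Let $\pi$ be a discrete series representation of $L^2(X)$. Then $(H',0)$ is elliptic, and $\pi$ is a direct summand of some $\pi(\kq,\xi)$ with $\xi$ weakly fair.
\end{proposition}
\begin{proof}
If $\ka=0$, then $X$ is a point, so suppose that $\ka\neq0$. Let $\lambda$ be a parameter of $\pi$. We apply Proposition \ref{prop ray}, then Proposition \ref{prop wall}, and then Proposition \ref{prop ray} again. This gives discrete series representations
\begin{equation}\label{eq chain}
\pi\prec_{c|\lambda|}\pi_1\prec_C\pi_2\prec_{c'|\lambda'|}\pi_3,
\end{equation}
with parameters $\lambda$, $(1+c)\lambda$, $\lambda'$ and $(1+c')\lambda'$. Here $\lambda'$ is generic, and within distance $C$ of $(1+c)\lambda$. We fix a large $c$, and then let $c'$ tend to infinity.

Suppose that $w(\rho_{\kl}-(1+c')\lambda')\in\rho_{\kl}+\ka$. For large $c'$, this forces $w\lambda'\in\ka$, so $w\lambda'$ has centraliser $\kl$. The second alternative in Theorem \ref{thm HO}(c) is therefore excluded, and $\pi_3$ is attached to the orbit of an element $\xi_3$. We conjugate $\xi_3$ under $\bG$ into the centre of $\kl$, and compare infinitesimal characters. Then $\xi_3$ is real, and lies at bounded distance from $-(1+c')w\lambda'$, for some $w\in W$. For large $c'$, it follows that $w\lambda'$ is central in $\kl$, that $w$ normalises $\kl$, and that $\xi_3=-(1+c')w\lambda'$. So
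\[
\pi_3=\pi(\kq,(1+c')\xi_2),
\]
where $i\xi_2$ is elliptic and $\xi_2$ is conjugate to $-\lambda'$ under $\bG$. Such elements $\xi_2$ form finitely many $G$-orbits. By Theorem \ref{thm HO}(d), one of these lies in the closure of $iG\cdot\kh'^{\perp}$.

So for all $\eta$ in a nonempty open subset of $\kh'^{\perp}$, the semisimple part of $-i\eta$ is conjugate to a point $z\in\kt$ close to $\lambda'$. By Theorem \ref{thm HO}(a), we have $z\in W\ka^{\C}$, so $z\in\ka^{\C}$ by genericity. Since $\eta$ is real, $\bar z=sz$ for some $s\in\tilde W$. As $z$ is close to $\lambda'$, this element $s$ fixes $\lambda'$, and hence all of $\ka$. So $z$ is real, and $\eta$ is weakly elliptic. This proves the first claim.

For the second claim, we go back along \eqref{eq chain}. Identify the Levi factor of $\kq$ with $\kl$, so that $\xi_2=-\lambda'$. Set $\xi_0=-\lambda$, $\xi_1=-(1+c)\lambda$ and $\xi_3=(1+c')\xi_2$, and write $\pi_0=\pi$. All $\xi_j$ are weakly fair for $\kq$, because $c$ is large.

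Suppose that $\pi_{j+1}$ is a constituent of $\pi(\kq,\xi_{j+1})$. Then $\pi_j$ is a constituent of $\pi(\kq,\xi_{j+1})\otimes F$, with $F$ as in \eqref{eq chain}. So $\pi_j$ occurs in the cohomological induction, in some degree, of the character for $\xi_{j+1}$ tensored with an irreducible $\kl$-constituent of $F$; see Chapter VII of \cite{KV}. Let $\gamma$ be the highest weight of that constituent. Then for some $w\in W$,
\begin{equation}\label{eq back}
\xi_{j+1}+\gamma+\rho_{\kl}=w(\xi_j+\rho_{\kl}).
\end{equation}

We claim that $\gamma=\xi_j-\xi_{j+1}$. Taking norms in \eqref{eq back}, and using $\ip{\gamma}{\rho_{\kl}}\geq0$, we get $|\xi_{j+1}+\gamma|\leq|\xi_j|$. For $j=0$ and $j=2$, we have $|\gamma|\leq|\xi_{j+1}|-|\xi_j|$, and $\xi_j$ is a positive multiple of $\xi_{j+1}$. So the claim follows in these cases. For $j=1$, the weight $\gamma'=\xi_2-\xi_1+\gamma$ has length at most $2C$, so $w\xi_1=\xi_1$ because $c$ is large. Then $|\gamma'+\rho_{\kl}|=|\rho_{\kl}|$. As $\gamma'$ is dominant for $\kl$, it is zero.

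So $\pi_j$ occurs in the cohomological induction of the character for $\xi_j$. Since $\xi_j$ is weakly fair, $\pi_j$ is a direct summand of $\pi(\kq,\xi_j)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm main}}\label{sec proof}

By Proposition \ref{prop reduce}, we may suppose that $(H,\psi)$ is a Whittaker datum with $H$ unimodular. We no longer assume that $G$ is connected.

We first show that $(\ker\psi,0)$ is good. Every discrete series representation of $L^2(G/\ker\psi)$ embeds in $\Ind_{G^0}^GL^2(G^0/H')$. So it embeds in $\Ind_{G^0}^G\pi$, for a discrete series representation $\pi$ of $L^2(G^0/H')$. Proposition \ref{prop X} now gives (b), and necessity in (a). Sufficiency follows from Theorem \ref{thm HO}(a) and (b), the case $\kh'=\kg$ being trivial.

This completes the proof if $\psi=0$. Otherwise, $H/\ker\psi\cong\R$, so
\[
L^2(G/\ker\psi)\cong\int^{\oplus}_{\R}\Pi(H,c\psi)\,dc,\qquad\kh'^{\perp}=\kh^{\perp}\cup\bigcup_{c\neq0}c\,A(H,\psi).
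\]
The group $\exp(\R\sh)$ normalises $H$ and rescales $\psi$. So $\Pi(H,c\psi)$ is equivalent to $\Pi(H,\psi)$ if $c>0$, and to its complex conjugate if $c<0$. Hence $\Pi(H,\psi)$ has a discrete series representation if and only if $L^2(G/\ker\psi)$ has one, and each of its discrete series representations occurs in the latter space. By the second equality, $(H,\psi)$ is elliptic if and only if $(\ker\psi,0)$ is. So $(H,\psi)$ is good. \hfill$\square$

\begin{small}
\begin{thebibliography}{99}

\bibitem{AG} A.~Aizenbud and D.~Gourevitch. Schwartz functions on Nash manifolds. \emph{Int. Math. Res. Not.}, 2008.

\bibitem{AS} M.~Atiyah and W.~Schmid. A geometric construction of the discrete series for semisimple Lie groups. \emph{Invent. Math.} 42, 1977.

\bibitem{Bernstein} J.~Bernstein. The analytic continuation of generalized functions with respect to a parameter. \emph{Funct. Anal. Appl.} 6, 1972.

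\bibitem{BG} J.~Bernstein and S.~Gelfand. Tensor products of finite and infinite dimensional representations of semisimple Lie algebras. \emph{Compositio Math.} 41, 1980.

\bibitem{DKKS} P.~Delorme, F.~Knop, B.~Kr\"otz and H.~Schlichtkrull. Plancherel theory for real spherical spaces: construction of the Bernstein morphisms. \emph{J. Amer. Math. Soc.} 34, 2021.

\bibitem{FJ} M.~Flensted-Jensen. Discrete series for semisimple symmetric spaces. \emph{Ann. of Math.} 111, 1980.

\bibitem{GG} W.~L.~Gan and V.~Ginzburg. Quantization of Slodowy slices. \emph{Int. Math. Res. Not.}, 2002.

\bibitem{GGS} R.~Gomez, D.~Gourevitch and S.~Sahi. Generalized and degenerate Whittaker models. \emph{Compos. Math.} 153, 2017; Whittaker supports for representations of reductive groups. \emph{Ann. Inst. Fourier} 71, 2021.

\bibitem{HC66} Harish-Chandra. Discrete series for semisimple Lie groups II. \emph{Acta Math.} 116, 1966.

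\bibitem{HO} B.~Harris and Y.~Oshima. On the asymptotic support of Plancherel measures for homogeneous spaces. \emph{Duke Math. J.} 173, 2024. Numbering as in arXiv:2201.11293.

\bibitem{HW} P.~Hochs and H.~Wang. A fixed point formula and Harish-Chandra's character formula. \emph{Proc. Lond. Math. Soc.} 116, 2018.

\bibitem{HK} R.~Hotta and M.~Kashiwara. The invariant holonomic system on a semisimple Lie algebra. \emph{Invent. Math.} 75, 1984.

\bibitem{Knapp} A.~Knapp. \emph{Representation theory of semisimple groups}. Princeton University Press, 1986.

\bibitem{KV} A.~Knapp and D.~Vogan. \emph{Cohomological induction and unitary representations}. Princeton University Press, 1995.

\bibitem{Knop} F.~Knop. A Harish-Chandra homomorphism for reductive group actions. \emph{Ann. of Math.} 140, 1994.

\bibitem{Kobayashi} T.~Kobayashi. Conjectures on reductive homogeneous spaces. arXiv:2204.08854.

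\bibitem{KKOS1} B.~Kr\"otz, J.~Kuit, E.~Opdam and H.~Schlichtkrull. The infinitesimal characters of discrete series for real spherical spaces. \emph{Geom. Funct. Anal.} 30, 2020.

\bibitem{KKOS2} B.~Kr\"otz, J.~Kuit, E.~Opdam and H.~Schlichtkrull. Ellipticity and discrete series. \emph{J. Reine Angew. Math.} 782, 2022.

\bibitem{Lafforgue} V.~Lafforgue. Banach $KK$-theory and the Baum--Connes conjecture. \emph{Proceedings of the ICM, Beijing}, 2002.

\bibitem{Luna} D.~Luna. Adh\'erences d'orbite et invariants. \emph{Invent. Math.} 29, 1975.

\bibitem{MO} K.~Maeda and Y.~Oshima. Square integrability of regular representations on reductive homogeneous spaces. arXiv:2601.02188.

\bibitem{MN} K.~McGerty and T.~Nevins. Compatibility of $t$-structures for quantum symplectic resolutions. \emph{Duke Math. J.} 165, 2016.

\bibitem{MFS} T.~Monteiro Fernandes and C.~Sabbah. Riemann--Hilbert correspondence for mixed twistor $\mathcal D$-modules. \emph{J. Inst. Math. Jussieu} 18, 2019.

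\bibitem{OM} T.~Oshima and T.~Matsuki. A description of discrete series for semisimple symmetric spaces. \emph{Adv. Stud. Pure Math.} 4, 1984.

\bibitem{SVdB} \v S.~\v Spenko and M.~Van den Bergh. Non-commutative resolutions of quotient singularities for reductive groups. \emph{Invent. Math.} 210, 2017.

\bibitem{Vogan79} D.~Vogan. The algebraic structure of the representations of semisimple Lie groups I. \emph{Ann. of Math.} 109, 1979.

\bibitem{Vogan84} D.~Vogan. Unitarizability of certain series of representations. \emph{Ann. of Math.} 120, 1984.

\end{thebibliography}
\end{small}

\end{document}
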